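\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\MM{\mathcal{M}}
\def\EE{\mathcal{E}}
\def\DD{\mathcal{D}}
\def\OO{\mathcal{O}}
\def\UU{\mathcal{U}}
\def\cA{\mathcal{A}}
\def\la{\lambda}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\title[The spectrum of the $p$-Laplacian need not be discrete]{The spectrum of the Dirichlet $p$-Laplacian\\ need not be discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $p\in(1,2)$ we construct a bounded connected open subset of the plane in which the Dirichlet $p$-Laplacian has infinitely many eigenvalues between its second and third Lusternik--Schnirelmann eigenvalues. The construction also gives a bounded domain with non-discrete spectrum in every dimension $N\geq 3$. The eigenvalues are found as local minima of the nodal energy.
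\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$ be a bounded open set and let $p>1$. This paper deals with the {\it eigenvalue problem}
\begin{equation}\label{P}\tag{$\mathcal{P}$}
\left\{
\begin{aligned}
-\Delta_p u&=\la|u|^{p-2}u &&\hbox{in }\Omega,\\
u&=0 &&\hbox{on }\partial\Omega,
\end{aligned}
\right.
\end{equation}
where $\Delta_pu={\rm div}(|\nabla u|^{p-2}\nabla u)$. A {\it domain} is a connected open set. We abbreviate $W(\Omega):=W^{1,p}_0(\Omega)$ and extend its elements by zero. We also write $\|v\|$ for the $L^p$ norm, $v^\pm:=\max\{\pm v,0\}$, and
$$
E(v):=\int|\nabla v|^p,\qquad \Phi_\la(v):=E(v)-\la\|v\|^p .
$$

\begin{definition}
A number $\la$ is an eigenvalue of $\Omega$, with eigenfunction $u\in W(\Omega)\setminus\{0\}$, if
\begin{equation}\label{weak}
\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi=\la\int|u|^{p-2}u\varphi\qquad\hbox{for all }\varphi\in W(\Omega).
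\end{equation}
The spectrum is the set of all eigenvalues. The nodal set of $u$ is $Z(u):=\{x\in\Omega: u(x)=0\}$, and its nodal domains are the components of $\Omega\setminus Z(u)$.
\end{definition}

The spectrum is closed. It contains the Lusternik--Schnirelmann values
$$
\la_k(\Omega):=\inf_A\max_A E,
$$
where $A$ runs over the compact symmetric subsets of $\{v\in W(\Omega):\|v\|=1\}$ of Krasnoselskii genus at least $k$. These values tend to infinity. If $\Omega$ is a domain, then $\la_1$ is isolated and $\la_2$ is the next eigenvalue (see \cite{An,AT,Li}). For $p\neq2$ and $N\ge2$, it is a long-standing question whether the spectrum of every bounded domain is discrete; we refer to Lindqvist's survey \cite{Li}.

\medskip
Eigenvalues outside the sequence $\{\la_k\}$ were found by Binding and Rynne \cite{BR} for a periodic problem with a potential. For \eqref{P} they were found by Bobkov \cite{Bo}, in certain rectangles and with $p$ close to $2$. These results do not give an accumulation point. Brasco and Franzina \cite{BF} obtained a non-discrete spectrum for a different problem, in which the $L^p$ constraint is replaced by an $L^q$ constraint with $q<p$, on an open set with infinitely many components. That mechanism is absent when $q=p$, since only finitely many components then contribute to a bounded part of the spectrum. We know of no earlier example for \eqref{P}. (We know the very recent preprint \cite{Sp} only by its title and part of its bibliography, and have not compared our results with it.)

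\medskip
Our starting point is the work of Agudelo, Restrepo and V\'elez \cite{ARV} on superlinear problems. They show that local minimizers on the nodal Nehari set are solutions with the least possible Morse index, and that strict local minimizers survive a singular perturbation of the problem. We use the link between index and minimality in the opposite direction. Given a nodal solution of saddle type, we lower its Morse index by a very small change of the domain, until it becomes a strict local minimizer. Its level then survives, up to a small error, all sufficiently small later changes, and the operation can be repeated.

\medskip
For the homogeneous problem \eqref{P}, the nodal Nehari set and its energy are replaced by
\begin{gather*}
\MM(\Omega):=\{(f,g)\in W(\Omega)^2:\ f,g\geq0,\ fg=0,\ \|f\|=\|g\|=1\},\\
J(f,g):=\max\{E(f),E(g)\}.
\end{gather*}
The set $\MM(\Omega)$ carries the distance $\max\{\|f-f'\|,\|g-g'\|\}$. It is known that $\min J=\la_2(\Omega)$ (see \cite{BK}). For a sign-changing $v$ we put $\pi(v):=(v^+/\|v^+\|,v^-/\|v^-\|)$. Finally, for open sets, $\Omega_j\to\Omega$ will mean that $\Omega_j\subset\Omega$ and that each $v\in W(\Omega)$ is the strong limit of some sequence $v_j\in W(\Omega_j)$.

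\medskip
We answer the question in the negative.

\begin{theorem}\label{T1}
For every $p\in(1,2)$ there is a bounded domain $\Omega\subset\R^2$ with eigenvalues $\mu_k$ such that
$$
\la_2(\Omega)<\mu_1<\mu_2<\cdots<\la_3(\Omega)\qquad\hbox{and}\qquad\mu_k\to\la_3(\Omega).
$$
All the corresponding eigenfunctions have exactly two nodal domains.
\end{theorem}

Thus $\la_3(\Omega)$ is not isolated, and no sequence tending to infinity, whatever minimax scheme defines it, exhausts the spectrum. Discreteness fails in higher dimensions too.

\begin{theorem}\label{T2}
For every $p\in(1,2)$ and $N\geq3$ there is a bounded domain of $\R^N$ whose spectrum has a finite accumulation point.
\end{theorem}

The operation that we iterate is the following one.

\begin{theorem}\label{T3}
Let $p\in(1,2)$, let $\Omega$ be a subdomain of a disc $B$ with $\la_3(\Omega)<3^{p/2}\la_1(B)$, and let $u$ be an eigenfunction for $\la_3(\Omega)$. Then there are domains $\Omega_n\to\Omega$, with $\Omega\setminus\Omega_n\subset Z(u)$, such that
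\begin{itemize}
\item[(i)] $\pi(u)$ is a strict local minimizer of $J$ on $\MM(\Omega_n)$, and
\item[(ii)] $\la_3(\Omega_n)>\la_3(\Omega)$.
\end{itemize}
\end{theorem}

The reason is a mismatch between two capacities. Near its nodal line, the second variation at $u$ is an $H^1$ form, whereas the problem is posed in $W^{1,p}$. When $p<2$, a row of tiny slits along the nodal line can be negligible in $W^{1,p}$ and still act as a solid wall in $H^1$, in the sense familiar from homogenization \cite{CiMu}.

\medskip
The iteration needs some care. If the slits became dense in a curve, that curve would be a true wall of the limiting open set, and it would destroy the minimizers. We therefore prove a version of Theorem \ref{T3} in which the slits avoid a prescribed compact set. We claim no regularity for the boundary of the resulting domain. The paper does not decide the question for smooth domains or for $p>2$.

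\medskip
Section 2 collects the variational lemmas, and Section 3 describes the nodal sets. In Section 4 we study the second variation when part of the nodal set is held fixed. Theorem \ref{T3} is proved in Section 5, and Theorems \ref{T1} and \ref{T2} in Section 6.

\section{Qualitative lemmas and local minimizers}

From now on $p\in(1,2)$. To treat all dimensions at once, we work in the plane with a weight. Fix $N\geq2$, let $B$ be the unit disc centred at $(L,0)$, and put $\omega(x):=x_1^{N-2}$ and $\kappa:=\sup_B\omega/\inf_B\omega$. We take $L>2$ so large that
\begin{equation}\label{kappa}
\kappa^2(35/12)^{p/2}<3^{p/2}.
\end{equation}
All open sets $\Omega$ will be contained in $B$. The integrals in $E$, $\|\cdot\|$, \eqref{weak} and below are taken with respect to $\omega\,dx$. For $N=2$ this is the original problem. We write $\EE(\Omega)$ for the set of eigenfunctions for $\la_3(\Omega)$ with $\|u\|=1$, and
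\begin{gather*}
\Omega^\delta:=\{x\in\Omega:\dist(x,\partial\Omega)\geq\delta\},\\
\capa(C):=\inf\{\|\chi\|^p_{W^{1,p}(\R^2)}:\ 0\leq\chi\leq1,\ \chi=1\hbox{ near }C\}.
\end{gather*}
This capacity is subadditive. It is positive on arcs, and it is at most $Cr^{2-p}$ on a disc of radius $r\leq 1$.

\medskip
We use the following standard facts, which are not affected by a smooth positive weight.
\begin{itemize}
\item[(S1)] Eigenfunctions satisfy interior $C^{1,\alpha}$ estimates \cite{To}. By Schauder theory they satisfy $C^2$ estimates where their gradient stays away from zero.
\item[(S2)] In a domain, $\la_1$ is simple, has a positive eigenfunction and is smaller than $\la_2$, and all the other eigenfunctions change sign \cite{Li}. If $D\subset\Omega$ is open and $v\in W(\Omega)\cap C(\Omega)$ vanishes on $\Omega\cap\partial D$, then $v1_D\in W(D)$.
\item[(S3)] If $A_j$ are admissible in the definition of $\la_3(\Omega)$ and $\max_{A_j}E\to\la_3(\Omega)$, then $\dist(A_j,\EE(\Omega))\to0$ in $W(\Omega)$. This is the minimax principle on $C^1$ manifolds \cite{Cu} combined with the Palais--Smale condition.
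\end{itemize}

The first lemma is the homogeneous counterpart of Lemma 10 and Theorem 4 in \cite{ARV}. For part (ii), see also \cite{KS}.

\begin{lemma}\label{wells}
Let $\Omega$ be open and let $a\in\MM(\Omega)$.
\begin{itemize}
\item[(i)] If $a$ is a local minimizer of $J$, then $J(a)$ is an eigenvalue of $\Omega$.
\item[(ii)] If $a$ is a strict local minimizer, there are $\rho\in(0,\frac12)$ and $b>J(a)$ such that $J\geq J(a)$ within distance $\rho$ of $a$, and $J\geq b$ at distance $\rho$. Suppose that $\Omega'\subset\Omega$ is open and that some $a'\in\MM(\Omega')$ within distance $\rho$ of $a$ has $J(a')<b$. Then $\Omega'$ has an eigenvalue in $[J(a),J(a')]$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Write $a=(f,g)$, $\la=J(a)$, $\Phi=\Phi_\la$ and $v_\theta=\theta f-(1-\theta)g$, so that $\Phi(v_\theta)\leq0$. Suppose that $D\Phi(v_\theta)\neq0$ for all $\theta\in[0,1]$. A partition of unity gives a continuous path $\zeta_\theta\in W(\Omega)$ with $D\Phi(v_\theta)\zeta_\theta\leq-2$. For small $t>0$, the functions $w_\theta=v_\theta+t\zeta_\theta$ then satisfy
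$$
\Phi(w_\theta^+)+\Phi(w_\theta^-)=\Phi(w_\theta)\leq-t .
$$
Put $\delta=t^\gamma$ with $1/p<\gamma<1$. Since $t=o(\delta)$, we have $\pi(w_\theta)\to a$ as $t\to0$, uniformly for $\theta\in[\delta,1-\delta]$. By local minimality, the two relatively open sets $\{\theta:\Phi(w^\pm_\theta)<0\}$, which cover $[\delta,1-\delta]$, are disjoint. At $\theta=1-\delta$ we have
$$
\Phi(w_\theta^+)\leq-t+\la\|w_\theta^-\|^p\leq-t+C\delta^p<0,
$$
and similarly $\Phi(w_\delta^-)<0$. This contradicts the connectedness of the interval. Hence some $v_\theta$ solves \eqref{weak}.

(ii) The sublevel sets of $J$ are compact, by Rellich's theorem and weak lower semicontinuity. This gives $\rho$ and $b$. It also shows that $J$ attains its minimum over the points of $\MM(\Omega')$ within distance $\rho$ of $a$. That minimum lies in $[J(a),J(a')]$, so it is attained at distance less than $\rho$, and (i) applies.
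\end{proof}

We call $\cA\subset\MM(\Omega)$ {\it essential} if it is compact in $W(\Omega)^2$, is invariant under the swap $(f,g)\mapsto(g,f)$, and admits no continuous map into $\{\pm1\}$ that changes sign under the swap.

\begin{lemma}\label{genus}
{\rm(i)} If $c>\la_3(\Omega)$, there is an essential set on which $J<c$.

{\rm(ii)} If $\cA$ is essential, there is a set $A$, admissible in the definition of $\la_3(\Omega)$, such that $\max_AE\leq\max_{\cA}J$ and $\pi(v)\in\cA$ for every sign-changing $v\in A$.
\end{lemma}

\begin{proof}
(i) Take an admissible $A$ on which $E<c$. The zero set $A_0\subset A$ of the odd function $\Phi_c(v^+)-\Phi_c(v^-)$ has genus at least two. On $A_0$ we have $\Phi_c(v^\pm)=\Phi_c(v)/2<0$. So $\pi(A_0)$ is essential, and $J<c$ there.

(ii) Let $\phi$ be the first entry of a fixed element of $\cA$. For $(f,g)\in\cA$ define
$$
\Psi(f,g,s):=
\begin{cases}
\left(\frac{1+s}2\right)^{1/p}f-\left(\frac{1-s}2\right)^{1/p}g,&|s|\leq1,\\[2pt]
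\left((2-s)f^p+(s-1)\phi^p\right)^{1/p},&1\leq s\leq2,
\end{cases}
$$
and extend it to $s\in[-2,2]$ by $\Psi(g,f,-s)=-\Psi(f,g,s)$. This map is continuous into $W(\Omega)$, and $\|\Psi\|=1$. By H\"older's inequality, $|\nabla(v^p+w^p)^{1/p}|^p\leq|\nabla v|^p+|\nabla w|^p$ for $v,w\geq0$. Hence $E(\Psi)\leq\max_\cA J$.

Let $A$ be the image of $\Psi$, and suppose that $h:A\to S^1$ is odd and continuous. The increment of the argument of $h$ along $s\mapsto\Psi(f,g,s)$ is an odd multiple of $\pi$, because this path joins $-\phi$ to $\phi$. The increment is continuous in $(f,g)$ and changes sign under the swap, which is impossible. So $A$ has genus at least three.
\end{proof}

\begin{lemma}\label{mosco}
Let $\Omega_j\to\Omega$. Then the following holds.
\begin{itemize}
\item[(i)] $\la_k(\Omega_j)\to\la_k(\Omega)$ for each $k$.
\item[(ii)] Every sequence $u_j\in\EE(\Omega_j)$ has a subsequence converging strongly to an element of $\EE(\Omega)$. In particular, $\EE(\Omega)$ is compact.
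\item[(iii)] If $\delta_j\to0^+$ and $C_j$ are compact sets with $\capa(C_j)\to0$, then $(\Omega_j\cap\inte\Omega^{\delta_j})\setminus C_j\to\Omega$.
\item[(iv)] If $\Omega$ is a domain, there are domains $V_j\to\Omega$ with $\overline{V_j}\subset\Omega_j$ for large $j$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By inclusion, $\la_k(\Omega_j)\geq\la_k(\Omega)$. Let $A$ be admissible for $\la_k(\Omega)$ and let $\varepsilon>0$. Approximating a finite net of $A$ and using a partition of unity, we find for large $j$ a continuous map $A\to W(\Omega_j)$ within $\varepsilon$ of the identity. Its odd part is also within $\varepsilon$ of the identity. After normalization, its image is admissible for $\la_k(\Omega_j)$.

(ii) Let $u$ be a weak limit, and take $v_j\in W(\Omega_j)$ with $v_j\to u$. Testing \eqref{weak} with $u_j-v_j$ gives $\int|\nabla u_j|^{p-2}\nabla u_j\cdot\nabla(u_j-u)\to0$. So the convergence is strong, and \eqref{weak} passes to the limit.

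(iii) Let $v\in C_c^\infty(\Omega)$ and take $v_j\in W(\Omega_j)$ with $v_j\to v$. After truncation, $|v_j|\leq|v|$. Take $0\le\chi_j\le1$ with $\chi_j=1$ near $C_j$ and $\chi_j\to0$ in $W^{1,p}$. Then $(1-\chi_j)v_j\to v$.

(iv) Choose a normalized first eigenfunction $\phi_j\geq0$ of $\Omega_j$ supported in a single component $U_j$. As in (ii), $\phi_j$ converges strongly to the positive first eigenfunction $\phi$ of $\Omega$. Any $v\in C_c^\infty(\Omega)$ satisfies $|v|\leq M\phi$ for some $M$. Truncating $v_j$ between $\pm M\phi_j$ shows that $U_j\to\Omega$. It remains to exhaust $U_j$ by relatively compact subdomains.
\end{proof}

Let $\la^0$ be the first eigenvalue of the unit disc without weight. We set
$$
\Lambda:=\kappa^{-1}3^{p/2}\la^0,\qquad \DD:=\{\Omega\subset B:\ \Omega\hbox{ is a domain and }\la_3(\Omega)<\Lambda\}.
$$

\begin{lemma}\label{start}
The disc $B$ belongs to $\DD$. If $\Omega\in\DD$, every eigenfunction with eigenvalue in $(\la_1(\Omega),\Lambda)$ has exactly two nodal domains.
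\end{lemma}

\begin{proof}
Use coordinates centred at the centre of $B$, and let $a^2=3/5$ and $b^2=6/25$. The ellipse $(a\cos\theta,\,b+b\sin\theta)$ lies in the closed upper half of $B$. Indeed, with $\sigma=\sin\theta$, its squared distance to the centre is $(1+\sigma)(21-9\sigma)/25\leq1$.

Transplant the radial first eigenfunction of the unit disc affinely to this ellipse. By Jensen's inequality, its unweighted Rayleigh quotient is
$$
\frac{\la^0}{2\pi}\int_0^{2\pi}\Big(\frac{\cos^2\theta}{a^2}+\frac{\sin^2\theta}{b^2}\Big)^{p/2}d\theta\leq(35/12)^{p/2}\la^0 .
$$
Let $f_\alpha$ be its normalized rotation by the angle $\alpha$. The pairs $(f_\alpha,f_{\alpha+\pi})$ form a connected swap-invariant set, which is therefore essential. Lemma \ref{genus} and \eqref{kappa} give $\la_3(B)\leq\kappa(35/12)^{p/2}\la^0<\Lambda$.

An eigenfunction with three nodal domains has one of area at most $\pi/3$. Its eigenvalue is then at least $\Lambda$, by (S2) and the Faber--Krahn inequality.
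\end{proof}

\section{Regularity of the nodal set}

For $\omega\equiv1$, the next lemma is contained in Theorem 1.2 of Liu, Wang and Yang \cite{LWY}, which rests on Mercuri's work \cite{Me1,Me2}. Since we need the weight, we give a proof. Like theirs, it uses the Bers--Nirenberg similarity principle.

\begin{lemma}\label{regular}
If $\Omega\in\DD$ and $u\in\EE(\Omega)$, then $\nabla u\neq0$ on $Z(u)$.
\end{lemma}

\begin{proof}
The function $\Delta_pu$ is locally bounded. Hence $|\nabla u|^{p-2}\nabla u\in W^{1,2}_{loc}$ by \cite{CM}, and $u\in W^{2,2}_{loc}$ because $p<2$. Put $z=x_1+ix_2$ and $g=u_{x_1}-iu_{x_2}$. Where $\nabla u=|\nabla u|e^{i\vartheta}\neq0$, the equation reads
$$
p\,g_{\bar z}+(p-2){\rm Re}(e^{2i\vartheta}g_z)=-\nabla\log\omega\cdot\nabla u-\la|u|^{p-2}u|\nabla u|^{2-p}.
$$
Also $Dg=0$ a.e. on $\{g=0\}$. Thus $|g_{\bar z}|\leq\frac{2-p}p|g_z|+C(|g|+|u|)$ a.e. It follows that the vector $Y=(g,u)\in\mathbb C^2$ solves
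$$
Y_{\bar z}-\mu Y_z=MY,
$$
with a measurable scalar $\mu$, $|\mu|\leq\frac{2-p}p<1$, and a bounded matrix $M$.

Suppose that $Y$ vanishes at a point, which we take as the origin. Set $\mu=0$ and $M=0$ outside a disc of small radius $r$. Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms. The operator $I-\mu\mathcal S$ is invertible on $L^q$ for some $q>2$; see \cite{AIM} for this and for the facts on quasiconformal maps used below. For small $r$, the equation
$$
\varrho=(I-\mu\mathcal S)^{-1}M(I+\mathcal C\varrho)
$$
is solved by contraction in $L^q$ of the disc. The matrix $S=I+\mathcal C\varrho$ is continuous, is close to $I$, and satisfies $S_{\bar z}-\mu S_z=MS$. So the entries of $S^{-1}Y$ solve the Beltrami equation. By Stoilow's factorization, $Y=S\,(P\circ\chi)$ near $0$, with $P$ holomorphic and $\chi$ a quasiconformal map of the plane fixing $0$.

Therefore either $u\equiv0$ near $0$, or $Y=\chi^k(c+o(1))$ with $k\geq1$ and $c\in\mathbb C^2\setminus\{0\}$. This alternative shows that the interior of $Z(u)$ is closed in $\Omega$, hence empty. So the second case occurs.

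Quasisymmetry gives $|\chi(y)|\leq C|\chi(x)|$ for $|y|\leq|x|$. Hence $|u(x)|\leq C|x||\chi(x)|^k$, and $c=(c_1,0)$ with $c_1\neq0$. Thus $0$ is an isolated zero of $\nabla u=\bar g$, of index $-k$. By Lemma 3.1 in \cite{AM}, the level set of a $C^1$ function through an isolated critical point of index $-k$ consists of $k+1$ curves crossing at that point. So $u$ has at least four sectors of alternating sign there. The Jordan curve theorem then gives at least three nodal domains, against Lemma \ref{start}.
\end{proof}

In particular, $Z(u)$ is a nonempty one-dimensional $C^2$ submanifold of $\Omega$, and both nodal domains are adjacent to each of its points. The vanishing of a Sobolev function on a relatively open part of $Z(u)$ is meant in the sense of traces. If $\psi\in W(\Omega)$ vanishes on all of $Z(u)$, then $\psi1_{\{u>0\}}\in W(\Omega)$.

\begin{lemma}\label{hausdorff}
Let $\Omega,\Omega_j\in\DD$, $u\in\EE(\Omega)$ and $v_j\in\EE(\Omega_j)$, with $v_j\to u$ in $W(B)$. If $x_j\in Z(v_j)$ and $x_j\to x\in\Omega$, then $u(x)=0$.
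\end{lemma}

\begin{proof}
Suppose that $u>0$ on a closed disc $\overline{B_r(x)}\subset\Omega$. For large $j$, the connected set $\{v_j<0\}$ contains points near $x_j$ and points outside this disc. So it meets $\partial B_s(x)$ for every $s\in(r/2,r)$. On the other hand, along a subsequence and for a.e. $s$, we have $v_j\to u$ in $W^{1,p}(\partial B_s(x))$, hence uniformly on that circle. This is a contradiction. The case $u(x)<0$ is the same.
\end{proof}

The slits will be cut out of the nodal set by a net of thin annuli,
$$
T_n:=\bigcup_{z\in n^{-1}\mathbb Z^2}\Big\{x:\ \big||x-z|-\tfrac1n\big|<\ell_n\Big\},\qquad \ell_n:=e^{-\sqrt n}.
$$
Circles are used so that no nodal line can run along the net.

\begin{lemma}\label{net}
Let $\Omega\in\DD$.
\begin{itemize}
\item[(i)] For each $\delta>0$, $\capa(Z(u)\cap\Omega^\delta\cap\overline{T_n})\to0$ as $n\to\infty$, uniformly for $u\in\EE(\Omega)$.
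\item[(ii)] Let $u_j\to u$ in $\EE(\Omega)$, let $n_j\to\infty$, and let $G\subset\Omega$ be open. If $\psi_j\rightharpoonup\psi$ in $H^1_{loc}(\Omega)$ and $\psi_j=0$ on $Z(u_j)\cap G\cap T_{n_j}$, then $\psi=0$ on $Z(u)\cap G$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By compactness, (S1) and Lemma \ref{regular}, the set $Z(u)\cap\Omega^\delta$ is covered by a bounded number of arcs of curvature at most $K$ and length at most $1/(10K)$, with $K$ independent of $u$. Let $\gamma$ be such an arc, parametrized by length, and suppose that it meets the closed annulus centred at $z$. For large $n$,
$$
(|\gamma-z|^2)''=2+2(\gamma-z)\cdot\gamma''\geq1
$$
along the whole arc. So $\gamma$ meets the annulus in at most two subarcs, each of length at most $C\sqrt{\ell_n}$. There are at most $Cn^2$ annuli to consider. The capacity is therefore at most $Cn^2\ell_n^{(2-p)/2}$, which tends to $0$.

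(ii) Near a point of $Z(u)\cap G$, say with $u_{x_2}\neq0$, the maps $x\mapsto(x_1,u_j(x))$ straighten $Z(u_j)$ and converge in $C^1$. Every point of the plane lies within $1/(\sqrt2\,n)$ of $n^{-1}\mathbb Z^2$. Hence, in these charts, each interval of the axis of length $d=C/n_j$ crosses an annulus, and contains an interval of length $\ell=c\,\ell_{n_j}$ on which $\psi_j=0$.

Let $I$ be an interval of length $d$, and let $w\in H^1(I\times(0,d))$ vanish on a subinterval of $I\times\{0\}$ of length $\ell\le d/2$. Then
$$
\int_Iw^2\leq C\,d\log(d/\ell)\int_{I\times(0,d)}|\nabla w|^2 .
$$
This standard inequality follows by comparing the means of $w$ over dyadic half-annuli around the subinterval. Summing over the intervals, we find that the squared $L^2$ norm of the trace of $\psi_j$ is $O(n_j^{-1/2})$. So the trace of $\psi$ vanishes.
\end{proof}

\section{Morse index with part of the nodal set held fixed}

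For vectors or scalars $\xi,\zeta$ and $t>0$, put
$$
H(t,\xi,\zeta):=t^{-2}\big(|\xi+t\zeta|^p-|\xi|^p-pt|\xi|^{p-2}\xi\cdot\zeta\big).
$$
Let $H(0,\xi,\zeta)$ be the limit as $t\to0^+$. Explicitly,
$$
H(0,\xi,\zeta)=\tfrac p2\big(|\xi|^{p-2}|\zeta|^2+(p-2)|\xi|^{p-4}(\xi\cdot\zeta)^2\big)\quad\hbox{if }\xi\neq0,
$$
while $H(0,0,0)=0$ and $H(0,0,\zeta)=\infty$ for $\zeta\neq0$. The function $H$ is lower semicontinuous, is convex in $\zeta$, and is continuous where $\xi\neq0$. It satisfies
\begin{equation}\label{compare}
C^{-1}H(t,\xi,\zeta)\leq(|\xi|+t|\zeta|)^{p-2}|\zeta|^2\leq CH(t,\xi,\zeta),\qquad C=C(p).
\end{equation}

Let $\Omega\in\DD$, $u\in\EE(\Omega)$ and $\la=\la_3(\Omega)$. For $t>0$ and $\psi\in W(\Omega)$, equation \eqref{weak} gives
\begin{equation}\label{expand}
\Phi_\la(u+t\psi)=t^2\Big(\int H(t,\nabla u,\nabla\psi)-\la\int H(t,u,\psi)\Big).
\end{equation}
For $t\geq0$, we call $(t,\psi)$ a {\it nonpositive direction} at $u$ if $\psi\in W(\Omega)$ and
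\begin{equation}\label{direction}
\int H(t,u,\psi)=1,\qquad\int H(t,\nabla u,\nabla\psi)\leq\la,\qquad\int(u^\pm)^{p-1}\psi=0 .
\end{equation}

\begin{definition}
Let $F\subset\Omega$ be compact, possibly empty. The function $u\in\EE(\Omega)$ is $F$-rigid if
\begin{itemize}
\item[(R1)] there is no nonpositive direction $(0,\psi)$ at $u$ with $\psi=0$ on $Z(u)\setminus F$, and
\item[(R2)] no element of $\EE(\Omega)$ other than $\pm u$ vanishes on $Z(u)\setminus F$.
\end{itemize}
\end{definition}

Condition (R1) concerns the variations that vanish on $Z(u)\setminus F$. It says that the second variation is positive on them, apart from the two directions $u^\pm$. Note that rigidity depends on $F$ only through the set $Z(u)\setminus F$.

\medskip
Weighted second variations of this kind were studied by Tak\'a\v c \cite{Ta} at the first eigenfunction, and compactness lemmas with shifted weights appear in \cite{FZ}. Here we need estimates that do not depend on the boundary. We write
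$$
a:=(|\nabla u|+t|\nabla\psi|)^{p-2}|\nabla\psi|^2,\quad b:=(|u|+t|\psi|)^{p-2}\psi^2,\quad h:=\frac{|\psi|}{|u|+t|\psi|}.
$$

\begin{lemma}\label{hardy}
Let $t\geq0$ and let $\psi\in W(\Omega)$ vanish on $Z(u)\setminus F$. Let $\eta:\R^2\to[0,1]$ be Lipschitz and zero near $F$. Then
$$
\int\eta^ph^2|\nabla u|^p+\|\eta^pb\|_{L^{2/(2-p)}}\leq C\int(a+b),
$$
where $C$ depends only on $p$, $\omega$ and the Lipschitz constant of $\eta$.
\end{lemma}

\begin{proof}
By monotone convergence we may assume $t>0$. Then $h\leq1/t$, so $X:=h^2|\nabla u|^p$ is integrable. For every $\varepsilon>0$,
\begin{equation}\label{young}
h^{2-p}|\nabla\psi|^p\leq\varepsilon X+C_\varepsilon a .
\end{equation}
Where $t|\nabla\psi|\leq|\nabla u|$, this is Young's inequality with exponents $\frac2{2-p}$ and $\frac2p$. Elsewhere it follows from $h\leq1/t$.

The function $h|\psi|$ is a Lipschitz function of $(u,\psi)$, and it is at most $|\psi|/t$. So $\eta^p\,{\rm sgn}(u)\,h|\psi|\in W(\Omega)$, and \eqref{weak} gives
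\begin{multline}\label{test}
\int\eta^pX+\la\int\eta^p|u|^{p-1}h|\psi|\\
=\int|\nabla u|^{p-2}\nabla|u|\cdot\Big(\eta^p(2h-th^2)\nabla|\psi|+p\eta^{p-1}h|\psi|\nabla\eta\Big).
\end{multline}
We have
$$
h|\nabla u|^{p-1}|\nabla\psi|=X^{1-1/p}(h^{2-p}|\nabla\psi|^p)^{1/p},\qquad h|\psi||\nabla u|^{p-1}=X^{1-1/p}b^{1/p}.
$$
Young's inequality and \eqref{young} now give $\int\eta^pX\leq C\int(a+b)$.

Finally, $b^{1/p}=|\psi|^{2/p}(|u|+t|\psi|)^{1-2/p}$ belongs to $W(\Omega)$, and
$$
|\nabla b^{1/p}|^p\leq C\big(h^{2-p}|\nabla\psi|^p+X\big)\leq C(a+X).
$$
The Sobolev inequality for $\eta b^{1/p}$ finishes the proof.
\end{proof}

We say that $\Omega_j\to\Omega$ {\it relative to} a compact set $F$ if $\Omega_j,\Omega\in\DD$, $\Omega_j\to\Omega$, and a fixed neighbourhood of $F$ lies in every $\Omega_j$.

\begin{lemma}\label{compact}
Let $\Omega_j\to\Omega$ relative to $F$, and let $u_j\in\EE(\Omega_j)$ converge to $u\in\EE(\Omega)$. Let $(t_j,\psi_j)$ be nonpositive directions at $u_j$, with $t_j\to0$, with $t_j\psi_j$ bounded in $W(B)$, and with $\psi_j=0$ on $Z(u_j)\setminus F$. Then a subsequence of $\psi_j$ converges weakly in $W(\Omega)$ to some $\psi$, and $(0,\psi)$ is a nonpositive direction at $u$.
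\end{lemma}

\begin{proof}
Define $a_j$ and $b_j$ as above. By \eqref{compare}, $\int(a_j+b_j)\leq C$. H\"older's inequality gives
$$
\int|\nabla\psi_j|^p\leq\Big(\int a_j\Big)^{p/2}\Big(\int(|\nabla u_j|+t_j|\nabla\psi_j|)^p\Big)^{1-p/2}\leq C .
$$
So we may assume that $\psi_j\rightharpoonup\psi$ and that $(u_j,\psi_j)\to(u,\psi)$ a.e. The last condition in \eqref{direction} passes to the limit. So does the second one, by Ioffe's theorem \cite{Io}: the integral of a nonnegative lower semicontinuous integrand, convex in its last variable, is lower semicontinuous under weak convergence in that variable and strong convergence in the others. Since $u\neq0$ a.e. in $\Omega$, the first condition passes to the limit as soon as $\{b_j\}$ is uniformly integrable. We check this on three regions.

Let $F'$ be a compact neighbourhood of $F$ such that a fixed neighbourhood of $F'$ lies in every $\Omega_j$. Outside $F'$, uniform integrability follows from Lemma \ref{hardy}.

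On $\{|u_j|\geq\tau\}$ we have $b_j\leq\tau^{p-2}\psi_j^2$. Here $\psi_j$ is bounded in $L^{2p/(2-p)}$, and $2p/(2-p)>2$.

It remains to show that, for small $\tau$ and large $j$,
\begin{equation}\label{strip}
\int_{F'\cap\{|u_j|<\tau\}}b_j\leq C\tau^{p-1}.
\end{equation}
We have $u_j\to u$ in $C^1$ near $F'$. By Lemma \ref{regular}, the set in \eqref{strip} is covered by finitely many fixed squares. Each of them is a union of parallel segments $I$ along which $|u_j'|\geq c>0$. The function $\Theta(s)=(1+t_js)^{p-2}s^2$ is increasing and convex, and $\Theta(2s)\leq4\Theta(s)$. Since $u_j$ and $\nabla u_j$ are bounded on the squares, Jensen's inequality gives, for a.e. $I$,
$$
\Theta\big(\sup_I|\psi_j|\big)\leq C\int_I\big(\Theta(|\psi_j|)+\Theta(|\nabla\psi_j|)\big)\leq C\int_I(a_j+b_j).
$$
Moreover, $b_j\leq|u_j|^{p-2}\Theta(|\psi_j|)$ where $|u_j|\leq1$, and $\int_{I\cap\{|u_j|<\tau\}}|u_j|^{p-2}\leq C\tau^{p-1}$. Integrating over the segments gives \eqref{strip}.
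\end{proof}

Nonpositive directions arise from competitors in the following way.

\begin{lemma}\label{competitor}
Let $\Omega_j\to\Omega$ in $\DD$, and let $u_j\in\EE(\Omega_j)$ converge to $u\in\EE(\Omega)$. Suppose that $(f_j,g_j)\in\MM(\Omega_j)$ satisfy
$$
(f_j,g_j)\to\pi(u),\qquad(f_j,g_j)\neq\pi(u_j),\qquad J(f_j,g_j)\leq\la_3(\Omega_j).
$$
Then, for large $j$, there are bounded $\alpha_j,\beta_j>0$ and nonpositive directions $(t_j,\psi_j)$ at $u_j$, with $t_j\to0^+$, such that
$$
t_j\psi_j=\alpha_jf_j-\beta_jg_j-u_j\to0\quad\hbox{in }W(B).
$$
\end{lemma}

\begin{proof}
Both entries of $\pi(u)$ have energy $\la_3(\Omega)$. By uniform convexity, $(f_j,g_j)\to\pi(u)$ strongly in $W(B)^2$. Put $\varphi_j=\alpha_jf_j-\beta_jg_j-u_j$. The conditions $\int(u_j^\pm)^{p-1}\varphi_j=0$ form a linear system whose matrix tends to an invertible diagonal one. They determine $\alpha_j\to\|u^+\|$ and $\beta_j\to\|u^-\|$. Thus $\varphi_j\to0$, and $\varphi_j\neq0$ because $(f_j,g_j)\neq\pi(u_j)$.

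Set $t_j^2=\int H(1,u_j,\varphi_j)$ and $\psi_j=\varphi_j/t_j$. Since $f_jg_j=0$, we have $\Phi_{\la_3(\Omega_j)}(u_j+\varphi_j)\leq0$. Now \eqref{expand} gives \eqref{direction}.
\end{proof}

\begin{lemma}\label{base}
If $\Omega\in\DD$, every $u\in\EE(\Omega)$ is $\emptyset$-rigid.
\end{lemma}

\begin{proof}
Let $(0,\psi)$ be a nonpositive direction with $\psi=0$ on $Z(u)$, and put $k=\psi/u$. By Lemma \ref{hardy}, $k^2|\nabla u|^p$ is integrable. So we may take $\eta=1$ and let $t\to0$ in \eqref{test}. We get
$$
\la\int|u|^{p-2}\psi^2=\int\big(2k|\nabla u|^{p-2}\nabla u\cdot\nabla\psi-k^2|\nabla u|^p\big).
$$
Multiplying by $p(p-1)/2$ and completing the square, we obtain
$$
\int H(0,\nabla u,\nabla\psi-k\nabla u)=\int H(0,\nabla u,\nabla\psi)-\la\int H(0,u,\psi)\leq0 .
$$
Hence $k$ is constant on each of the two nodal domains. The last condition in \eqref{direction} forces $\psi=0$, against the first one. This proves (R1).

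Let $v\in\EE(\Omega)$ vanish on $Z(u)$. By (S2), $\la_3(\Omega)$ is the first eigenvalue of each nodal domain of $u$, and $v$ is a multiple of $u$ on each. The two factors agree, because $v\in C^1(\Omega)$ and $\nabla u\neq0$ on $Z(u)$. This proves (R2).
\end{proof}

Next we show that rigidity survives small changes of the domain, and also the passage from a solid wall to a row of slits. Put $F(r):=\{x:\dist(x,F)\leq r\}$, with $F(r)=\emptyset$ if $F=\emptyset$.

\begin{lemma}\label{open}
Let $\Omega_j\to\Omega$ relative to $F$, and let $u_j\in\EE(\Omega_j)$ converge to an $F$-rigid $u\in\EE(\Omega)$. Assume that either
\begin{itemize}
\item[(a)] $F_j=F(r_j)$, with $0\leq r_j\to0$, or
\item[(b)] $\Omega_j=\Omega$ and $F_j=F\cup(\Omega^\delta\setminus T_{n_j})$, with $F\subset\Omega^\delta$ and $n_j\to\infty$.
\end{itemize}
Then $u_j$ is $F_j$-rigid for large $j$.
\end{lemma}

\begin{proof}
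We first record a closure property.

\smallskip
$(*)$ Let $\psi_j\in W(\Omega_j)$ vanish on $Z(u_j)\setminus F_j$ and converge weakly to $\psi$. In case (b), assume also that $\psi_j$ is bounded in $H^1_{loc}(\Omega)$. Then $\psi=0$ on $Z(u)\setminus F$.

\smallskip
In case (b) this is Lemma \ref{net}(ii). In case (a), take $\eta\in C_c^\infty(\Omega\setminus F)$. For large $j$ the functions $\eta\psi_j1_{\{u_j>0\}}$ are bounded in $W(B)$, and they converge in measure to $\eta\psi1_{\{u>0\}}$. So this limit lies in $W(B)$, which means that $\eta\psi=0$ on $Z(u)$.

In both cases, the sets $F_j$ eventually lie in a fixed compact set relative to which $\Omega_j\to\Omega$. We apply Lemma \ref{compact} with that set.

Suppose that (R1) fails along a subsequence, with directions $(0,\psi_j)$. Lemma \ref{compact} gives a nonpositive direction $(0,\psi)$ at $u$. In case (b), $\nabla u_j$ is locally bounded, so \eqref{compare} bounds $\psi_j$ in $H^1_{loc}$. Then $(*)$ contradicts (R1) for $u$.

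Suppose that (R2) fails along a subsequence, with functions $v_j\in\EE(\Omega_j)\setminus\{\pm u_j\}$. By Lemma \ref{mosco}, (S1), $(*)$ and (R2) for $u$, we may assume that $v_j\to u$, after a change of sign. We have $\pi(v_j)\neq\pi(u_j)$ by Lemma \ref{base}. Lemma \ref{competitor}, applied to $\pi(v_j)$, gives directions $(t_j,\psi_j)$ vanishing on $Z(u_j)\setminus F_j$. In case (b), both $\nabla u_j$ and $t_j\nabla\psi_j$ are locally bounded, so $\psi_j$ is again bounded in $H^1_{loc}$. Lemma \ref{compact} and $(*)$ contradict (R1) for $u$ as before.
\end{proof}

\begin{proposition}\label{thin}
Let $\Omega\in\DD$, and let $\EE_0\subset\EE(\Omega)$ be a compact set of $F$-rigid functions. Then there are $r>0$, numbers $\delta_n\to0^+$ and compact sets $F_n$ with $F(r)\subset F_n\subset\Omega$, such that every $u\in\EE_0$ is $F_n$-rigid and
\begin{equation}\label{small}
\capa\big((Z(u)\cap\Omega^{\delta_n})\setminus\inte F_n\big)<1/n .
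\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{open}(a) and the compactness of $\EE_0$, there is $r>0$ such that $F(r)\subset\Omega$ and all of $\EE_0$ is $F(r)$-rigid. Choose $\delta_n\to0^+$ with $F(r)\subset\Omega^{\delta_n}$. For fixed $n$, put
$$
F_n:=F(r)\cup(\Omega^{\delta_n/2}\setminus T_m).
$$
If $m$ is large, all of $\EE_0$ is $F_n$-rigid, by Lemma \ref{open}(b) and compactness. Since $\Omega^{\delta_n}\setminus\inte F_n\subset\overline{T_m}$, Lemma \ref{net}(i) gives \eqref{small} for large $m$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

By scaling and Lemma \ref{base}, Theorem \ref{T3} is the case $N=2$, $F=\emptyset$ of the next statement.

\begin{proposition}\label{pin}
Let $\Omega\in\DD$ and let $u\in\EE(\Omega)$ be $F$-rigid. Then there are domains $\Omega_n\to\Omega$ relative to $F$, with $\Omega\setminus\Omega_n\subset Z(u)$, such that $\pi(u)$ is a strict local minimizer of $J$ on $\MM(\Omega_n)$ and $\la_3(\Omega_n)>\la_3(\Omega)$.
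\end{proposition}

\begin{proof}
Apply Proposition \ref{thin} with $\EE_0=\{u\}$, and set
$$
\Omega_n:=\Omega\setminus\overline{Z(u)\setminus F_n}.
$$
These open sets contain $\inte F(r)$. By \eqref{small} and Lemma \ref{mosco}(iii), $\Omega_n\to\Omega$. Since arcs have positive capacity, $\Omega_n$ still meets $Z(u)$ for large $n$, and it is then connected. So $\Omega_n\in\DD$ for large $n$. Fix such an $n$ and put $c=\la_3(\Omega)$. We have $u\in W(\Omega_n)$ by (S2), and $J(\pi(u))=c$. Every element of $W(\Omega_n)$ vanishes on $Z(u)\setminus F_n$.

\medskip
\textbf{Claim 1.} $\pi(u)$ is a strict local minimizer on $\MM(\Omega_n)$.

\smallskip
Otherwise there are $(f_j,g_j)\in\MM(\Omega_n)\setminus\{\pi(u)\}$ tending to $\pi(u)$, with $J(f_j,g_j)\leq c$. Apply Lemmas \ref{competitor} and \ref{compact} with the constant sequences $\Omega$ and $u$, and with the compact set $F_n$. They give a nonpositive direction $(0,\psi)$ at $u$. Traces are weakly continuous, so $\psi=0$ on $Z(u)\setminus F_n$. This contradicts (R1).

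\medskip
\textbf{Claim 2.} $\la_3(\Omega_n)>c$.

\smallskip
Suppose that $\la_3(\Omega_n)=c$. By Lemma \ref{genus}(i), there are essential sets $\cA_j\subset\MM(\Omega_n)$ on which $J<c+1/j$. Let $\rho$ and $b$ be given by Lemma \ref{wells}(ii) for $\pi(u)$. The balls of radius $\rho$ around $\pi(u)$ and $\pi(-u)$ are disjoint, and the swap exchanges them. If $c+1/j<b$, then $\cA_j$ contains no point at distance $\rho$ from either centre. Hence the part $\cA_j'$ of $\cA_j$ outside both balls is open and closed in $\cA_j$. It is still essential, since an odd map $\cA_j'\to\{\pm1\}$ would extend to $\cA_j$.

Lemma \ref{genus}(ii) turns $\cA_j'$ into sets $A_j\subset W(\Omega_n)$. These are admissible for $\la_3(\Omega)$, and $\max_{A_j}E\to c$. By (S3) in the {\it larger} domain $\Omega$, along a subsequence some $v_j\in A_j$ converge to an element $v\in\EE(\Omega)$. As $v\in W(\Omega_n)$, condition (R2) gives $v=\pm u$. But then $v_j$ changes sign for large $j$, and $\pi(v_j)\in\cA_j'$ tends to $\pi(\pm u)$. This is impossible.
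\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

We iterate Proposition \ref{pin} while protecting larger and larger compact sets from later slits. A large protected set leaves room for slits near only a few nodal lines. We must therefore make sure that the later domains have a third eigenfunction with one of those nodal lines. The following notions keep track of this.

\medskip
A family $\OO\subset\DD$ of domains containing the compact set $F$ is {\it $F$-open} if, whenever $\Omega_j\to\Omega\in\OO$ relative to $F$, we have $\Omega_j\in\OO$ for large $j$. A triple $(F,\OO,\UU)$ is {\it good} if
\begin{itemize}
\item[(a)] $\OO$ is nonempty and $F$-open, and $\UU\subset W(B)$ is closed;
\item[(b)] for each $\Omega\in\OO$, the set $\EE(\Omega)\cap\UU$ is nonempty and consists of $F$-rigid functions.
\end{itemize}
By Lemmas \ref{start} and \ref{base}, the triple $(\emptyset,\DD,W(B))$ is good. The selection made in the next proof is a finite form of Fort's argument on semicontinuous set-valued maps \cite{Fo}.

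\begin{lemma}\label{refine}
Let $(F,\OO,\UU)$ be good and let $\Omega\in\OO$. Then there are good triples $(\widehat F_n,\widehat\OO_n,\widehat\UU_n)$ and domains $V_n\to\Omega$ such that $F\cup V_n\subset\widehat F_n$ and every member of $\widehat\OO_n$ is contained in $\Omega$.
\end{lemma}

\begin{proof}
Let $F_n$ and $\delta_n$ be given by Proposition \ref{thin} for $\EE_0=\EE(\Omega)\cap\UU$. Fix a dense sequence $\{w_i\}$ in $W(\Omega)$. For open $\Omega'\subset\Omega$ put
$$
d(\Omega'):=\sum_i2^{-i}\min\{1,\dist(w_i,W(\Omega'))\}.
$$
Then $\Omega_j\to\Omega$ if and only if $d(\Omega_j)\to0$. Also, $\Omega_j\to\Omega'$ implies $d(\Omega_j)\to d(\Omega')$. In the first two steps $n$ is fixed.

\medskip
\textbf{Step 1. A finite cover.} Let $C=\Omega^{\delta_n}\setminus\inte F_n$. For $u\in\EE_0$, use \eqref{small} to choose a bounded open set $G_u\supset Z(u)\cap C$ with $\capa(\overline{G_u})<1/n$. By Lemma \ref{hausdorff}, there is a closed ball $\UU_u\subset W(B)$ centred at $u$ such that
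\begin{equation}\label{tube}
Z(v)\cap C\subset G_u\qquad\hbox{whenever }\Omega'\in\DD\hbox{ and }v\in\EE(\Omega')\cap\UU_u .
\end{equation}
Choose finitely many of these balls, $\UU^1,\dots,\UU^M$, whose interiors cover $\EE_0$. Let $G^1,\dots,G^M$ be the corresponding open sets.

\medskip
\textbf{Step 2. Selection of one ball.} Let $\OO'$ consist of those $\Omega'\in\OO$ such that
\begin{itemize}
\item $F_n\subset\Omega'\subset\Omega$ and $d(\Omega')<1/n$;
\item every element of $\EE(\Omega')\cap\UU$ is $F_n$-rigid and lies in $\bigcup_i\inte\UU^i$.
\end{itemize}
This family contains $\Omega$. It is $F_n$-open by Lemmas \ref{mosco}(ii) and \ref{open}(a). For $\Omega'\in\OO'$, consider the nonempty set
$$
I(\Omega'):=\{i:\ \EE(\Omega')\cap\UU\cap\UU^i\neq\emptyset\}.
$$
Choose $\Omega_n^*\in\OO'$ for which this set has the fewest elements, and fix $i\in I(\Omega_n^*)$. Since the balls are closed, Lemma \ref{mosco}(ii) shows that
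$$
\OO'':=\{\Omega'\in\OO':\ I(\Omega')\subset I(\Omega_n^*)\}
$$
is $F_n$-open. By minimality, $i\in I(\Omega')$ for {\it every} $\Omega'\in\OO''$. So $(F_n,\OO'',\widehat\UU_n)$ is good, where $\widehat\UU_n:=\UU\cap\UU^i$. Write $G_n:=G^i$.

\medskip
\textbf{Step 3. The protected set.} We have $\Omega_n^*\to\Omega$. By parts (iii) and (iv) of Lemma \ref{mosco}, there are domains $V_n\to\Omega$ such that, for large $n$,
$$
\overline{V_n}\subset(\Omega_n^*\cap\inte\Omega^{\delta_n})\setminus\overline{G_n}.
$$
Put $\widehat F_n:=F_n\cup\overline{V_n}$ and $\widehat\OO_n:=\{\Omega'\in\OO'':\overline{V_n}\subset\Omega'\}$. This family contains $\Omega_n^*$ and is $\widehat F_n$-open. Let $\Omega'\in\widehat\OO_n$ and $v\in\EE(\Omega')\cap\widehat\UU_n$. By \eqref{tube}, $v$ has no zero in $\overline{V_n}\setminus F_n$. Therefore $Z(v)\setminus\widehat F_n=Z(v)\setminus F_n$, and $v$ is $\widehat F_n$-rigid.
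\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We carry out the construction for an arbitrary $N\geq2$. Start with $(F^1,\OO_1,\UU_1)=(\emptyset,\DD,W(B))$, and suppose that a good triple $(F^k,\OO_k,\UU_k)$ is given. Choose $\Omega_k\in\OO_k$ and $u_k\in\EE(\Omega_k)\cap\UU_k$. Since $\OO_k$ is $F^k$-open, Proposition \ref{pin} provides $\Omega_k'\in\OO_k$, contained in $\Omega_k$, such that $\pi(u_k)$ is a strict local minimizer on $\MM(\Omega'_k)$ and
$$
c_k:=\la_3(\Omega_k)=J(\pi(u_k))<\la_3(\Omega_k')=:c_k' .
$$
Let $\rho_k$ and $b_k$ be given by Lemma \ref{wells}(ii).

Apply Lemma \ref{refine} to $\Omega_k'$ and take $n$ large. We obtain a good triple $(F^{k+1},\OO_{k+1},\UU_{k+1})$ and a domain $V_k\subset\Omega_k'$. Here $F^k\cup V_k\subset F^{k+1}$, and all members of $\OO_{k+1}$ are contained in $\Omega_k'$. Since $V_k$ can be taken arbitrarily far along a sequence converging to $\Omega_k'$, we may also require that
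\begin{itemize}
\item[(1)] $\MM(V_k)$ has a point within distance $\rho_k$ of $\pi(u_k)$ at which $J<\min\{b_k,c_k'\}$;
\item[(2)] $\la_3(V_k)<\min\{\Lambda,\,c_k'+1/k\}$;
\item[(3)] $V_k\cap V_{k-1}\neq\emptyset$ if $k\geq2$.
\end{itemize}
For (3), note that $V_{k-1}\subset F^k\subset\Omega_k'$.

Now set
$$
\Omega:=\bigcup_kV_k .
$$
By (3) this is a domain, and by (2) it belongs to $\DD$. Moreover, $\Omega\subset\Omega_k'$ for every $k$. Indeed, $V_i\subset F^k\subset\Omega_k'$ if $i<k$, and $V_i\subset\Omega_i'\subset\Omega_k'$ if $i\geq k$.

By (1) and Lemma \ref{wells}(ii), $\Omega$ has an eigenvalue $\mu_k\in[c_k,c_k')$. Monotonicity under inclusion and (2) give
$$
c_k\leq\mu_k<c_k'\leq c_{k+1}\leq\la_3(\Omega)\leq\la_3(V_k)<c_{k+1}+\frac1k .
$$
So $\mu_k$ increases strictly to $\la_3(\Omega)$.

Take $N=2$. After discarding the first two terms, all the $\mu_k$ exceed $\la_2(\Omega)$. The statement on nodal domains follows from Lemma \ref{start}.
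\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $N\geq3$, and let $\Omega$ and $\mu_k$ be as above, for the weight $\omega=x_1^{N-2}$. The set
$$
\widetilde\Omega:=\{(y,z)\in\R^{N-1}\times\R:\ (|y|,z)\in\Omega\}
$$
is a bounded domain of $\R^N$. Let $u$ solve the weighted equation \eqref{weak} in $\Omega$ with eigenvalue $\mu_k$. Then $\widetilde u(y,z)=u(|y|,z)$ belongs to $W_0^{1,p}(\widetilde\Omega)$. It satisfies the weak form of \eqref{P} for all test functions that are invariant under rotations of $y$. By averaging over these rotations, it does so for all test functions. Hence the bounded, strictly increasing sequence $\{\mu_k\}$ lies in the spectrum of $\widetilde\Omega$.
\end{proof}

\medskip
{\bf Remark.} The two parts of Lemma \ref{net} require $n^2\ell_n^{(2-p)/2}\to0$ and $n^{-1}\log(1/\ell_n)\to0$. This is the decisive use of $p<2$. For $p\geq2$, a set of small $p$-capacity also has small $2$-capacity, so a different mechanism would be needed for $p>2$.

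\begin{thebibliography}{99}

\bibitem{ARV} O. Agudelo, D. Restrepo, C. V\'elez, {\it Existence and Morse index of least energy nodal solution of the $(p,2)$-laplacian}, arXiv:1812.02389.

\bibitem{AM} G. Alessandrini, R. Magnanini, {\it The index of isolated critical points and solutions of elliptic equations in the plane}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 19 (1992), 567--589.

\bibitem{An} A. Anane, {\it Simplicit\'e et isolation de la premi\`ere valeur propre du $p$-laplacien avec poids}, C. R. Acad. Sci. Paris S\'er. I 305 (1987), 725--728.

\bibitem{AT} A. Anane, N. Tsouli, {\it On the second eigenvalue of the $p$-Laplacian}, Pitman Res. Notes Math. Ser. 343, Longman, 1996, 1--9.

\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, {\it Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton Univ. Press, 2009.

\bibitem{BR} P. A. Binding, B. P. Rynne, {\it Variational and non-variational eigenvalues of the $p$-Laplacian}, J. Differential Equations 244 (2008), 24--39.

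\bibitem{Bo} V. Bobkov, {\it Non-Ljusternik--Schnirelman eigenvalues of the pure $p$-Laplacian exist}, preprint, 2026.

\bibitem{BK} V. Bobkov, S. Kolonitskii, {\it On a property of the nodal set of least energy sign-changing solutions for quasilinear elliptic equations}, Proc. Roy. Soc. Edinburgh Sect. A 149 (2019), 1163--1173.

\bibitem{BF} L. Brasco, G. Franzina, {\it A pathological example in nonlinear spectral theory}, Adv. Nonlinear Anal. 8 (2019), 707--714.

\bibitem{CM} A. Cianchi, V. Maz'ya, {\it Second-order two-sided estimates in nonlinear elliptic problems}, Arch. Ration. Mech. Anal. 229 (2018), 569--599.

\bibitem{CiMu} D. Cioranescu, F. Murat, {\it A strange term coming from nowhere}, in Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997, 45--93.

\bibitem{Cu} M. Cuesta, {\it Minimax theorems on $C^1$ manifolds via Ekeland variational principle}, Abstr. Appl. Anal. 2003, 757--768.

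\bibitem{FZ} A. Figalli, Y. R.-Y. Zhang, {\it Sharp gradient stability for the Sobolev inequality}, Duke Math. J. 171 (2022), 2407--2459.

\bibitem{Fo} M. K. Fort, {\it Points of continuity of semi-continuous functions}, Publ. Math. Debrecen 2 (1951), 100--102.

\bibitem{Io} A. D. Ioffe, {\it On lower semicontinuity of integral functionals. I}, SIAM J. Control Optim. 15 (1977), 521--538.

\bibitem{KS} R. V. Kohn, P. Sternberg, {\it Local minimisers and singular perturbations}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989), 69--84.

\bibitem{Li} P. Lindqvist, {\it A nonlinear eigenvalue problem}, in Topics in Mathematical Analysis, World Scientific, 2008, 175--203.

\bibitem{LWY} H. Liu, L. Wang, X. Yang, {\it Sharp bounds on nodal and singular sets of Dirichlet $p$-Laplacian eigenfunctions in planar domains}, arXiv:2612.46344.

\bibitem{Me1} C. Mercuri, {\it Unique continuation, nonexistence and bubbling for the critical $p$-Laplace equation in the plane}, arXiv:2609.34204.

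\bibitem{Me2} C. Mercuri, {\it Unique continuation, nonexistence and bubbling for the critical $p$-Laplace equation II: the degenerate elliptic case and higher dimensions}, arXiv:2611.06694.

\bibitem{Ta} P. Tak\'a\v c, {\it On the Fredholm alternative for the $p$-Laplacian at the first eigenvalue}, Indiana Univ. Math. J. 51 (2002), 187--237.

\bibitem{To} P. Tolksdorf, {\it Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984), 126--150.

\bibitem{Sp} {\it On the spectrum of the Dirichlet $p$-Laplacian}, arXiv:2612.42823.

\end{thebibliography}

\end{document}
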